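\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Property $(\beta)$ and universality for uniform quotient maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2010, Lima and Randrianarivony proved that $c_0$ is not a uniform quotient of a Banach space with property $(\beta)$. We determine all separable Banach spaces $X$ that have $c_0$ as a uniform quotient: they are those for which the Szlenk index of $X$ or of $X^*$ exceeds $\omega$. Moreover, each of them has every separable Banach space as a uniform quotient. Thus a separable reflexive space either can be renormed to have property $(\beta)$, or is universal for uniform quotient maps. We also remove the reflexivity assumption from the theorem of Baudier, Kalton and Lancien on embeddings of the countably branching tree.
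\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to Y$ be a map between real Banach spaces. Following \cite{BJLPS}, we call $f$ a \emph{uniform quotient map} if it is uniformly continuous and each $\eps>0$ admits a $\delta>0$ such that
\[
B(f(x),\delta)\subseteq f(B(x,\eps))\qquad\text{for all }x\in X.
\]
Such a map is onto, and $Y$ is then a \emph{uniform quotient} of $X$. One speaks of a \emph{Lipschitz quotient} when $f$ is Lipschitz and $\delta$ is proportional to $\eps$. The large scale version is due to Zhang \cite{Z1}: $Y$ is a \emph{coarse quotient} of $X$ if there are a map $f$ whose modulus of continuity is finite everywhere and a constant $K$ such that, for each $R$, there is an $r$ for which $B(f(x),R)$ always lies in the $K$-neighborhood of $f(B(x,r))$.

Two opposite phenomena are known. The first is rigidity. Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} showed that superreflexivity passes to uniform quotients. Lima and Randrianarivony \cite{LR} brought property $(\beta)$ of Rolewicz into the subject, and proved that a space with this property does not have $c_0$ as a uniform quotient. Their method was developed in \cite{DKLR,BZ}. Dilworth, Kutzarova and Randrianarivony \cite{DKR} then proved that having an equivalent norm with property $(\beta)$ passes to uniform quotients of separable spaces, and Zhang \cite{Z2} treated coarse quotients.

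The second is universality. Johnson, Lindenstrauss, Preiss and Schechtman \cite{JLPS} proved that a separable space containing $\ell_1$ has every separable Banach space as a Lipschitz quotient. Further spaces become universal for uniform quotients by being uniformly homeomorphic to one of these, as is Ribe's reflexive space \cite{R}. This leaves out a wide range of spaces, such as Tsirelson's space and its dual.

We show that nothing lies between the two phenomena. Write $\Sz$ for the Szlenk index.

\begin{thm*}
Let $X$ be a separable Banach space. If $\Sz(X)>\omega$ or $\Sz(X^*)>\omega$, then every separable Banach space is a uniform quotient of $X$. Otherwise $c_0$ is neither a uniform nor a coarse quotient of $X$.
\end{thm*}

For reflexive $X$, the second case occurs exactly when $X$ has an equivalent norm with property $(\beta)$. So the obstruction found in \cite{LR} is the only one in that class. It also follows that a separable space has such a norm if and only if all its uniform quotients are reflexive.

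Both halves of the theorem go through the countably branching tree. Baudier, Kalton and Lancien \cite{BKL} embedded this tree into every space of the first kind. They proved the converse for reflexive spaces, and Perreau \cite{P} extended it to quasi-reflexive spaces. Section \ref{trees} proves the converse for all Banach spaces. The main work is to turn an embedding of the tree into a quotient map defined on the whole space. Section \ref{small} reduces this to a problem about large distances. Section \ref{coordinates} extracts a system of coordinates from the embedding, and Sections \ref{cells} and \ref{chains} construct the map in these coordinates. The theorem and its consequences are in Section \ref{main}.

\section{Property $(\beta)$, Szlenk indices and trees}\label{trees}

In Kutzarova's formulation \cite{K}, a norm has \emph{property $(\beta)$} if each $\eps>0$ admits a $\delta>0$ such that $\inf_n\|x+x_n\|\le 2-\delta$ whenever $x\in B_X$ and $(x_n)$ is an $\eps$-separated sequence in $B_X$.

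For a weak$^*$-compact set $K\subseteq X^*$, let $s_\eps K$ be what remains after removing all relatively weak$^*$-open subsets of diameter less than $\eps$. The inequality $\Sz(X)\le\omega$ means that for each $\eps>0$ some finite iterate $s_\eps^nB_{X^*}$ is empty.

\begin{prop}[{\cite[Theorem 6.3]{DKLR}}]\label{renorm}
A separable Banach space $X$ has an equivalent norm with property $(\beta)$ if and only if $X$ is reflexive, $\Sz(X)\le\omega$ and $\Sz(X^*)\le\omega$.
\end{prop}

Let $T$ be the tree of finite sequences of positive integers, with its graph metric $d$, and let $T_N$ consist of the sequences of length at most $N$. We write $|t|$ for the length of $t$, $t|k$ for its ancestor of length $k$, $t^-$ for its predecessor, and $u\le t$ when $t$ extends $u$. Embeddings of $T$ are always bi-Lipschitz.

\begin{prop}[{\cite[Section 2]{BKL}}]\label{embed}
If $X$ is separable, and $\Sz(X)>\omega$ or $\Sz(X^*)>\omega$, then $T$ embeds into $X$.
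\end{prop}

For the converse we average over scales as in \cite{BKL}. We avoid reflexivity by applying the hypothesis on $\Sz(X)$ to norming functionals.

Fix a free ultrafilter $\U$ on $\N$, along which all limits in this section are taken. For a bounded map $v$ from $\N^N$ to a dual space, put
\[
\E_kv=\text{weak}^*\text{-}\lim_{n_{k+1}}\cdots\lim_{n_N}v,
\qquad
\|v\|_\U=\lim_{n_1}\cdots\lim_{n_N}\|v\|.
\]
A property holds \emph{almost everywhere} if the iterated limit of its indicator is $1$.

\begin{lem}\label{jumps}
Let $v:\N^N\to B_{Z^*}$, and suppose that $s_\eps^nB_{Z^*}=\emptyset$. If $0\le k_0\le\dots\le k_m\le N$, then
\[
\sum_{i=1}^m\|\E_{k_i}v-\E_{k_{i-1}}v\|_\U\le m\eps+2n.
\]
\end{lem}

\begin{proof}
If $\E_{k_i}v$ lies almost everywhere in a weak$^*$-compact set $K$, then so does $\E_{k_{i-1}}v$. If moreover the $i$th term exceeds $\eps$, then almost everywhere $\E_{k_{i-1}}v$ is a weak$^*$ limit of points of $K$ at distance more than $\eps$ from it, so it lies in $s_\eps K$. Hence fewer than $n$ terms exceed $\eps$.
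\end{proof}

\begin{thm}\label{converse}
If $\Sz(X)\le\omega$ and $\Sz(X^*)\le\omega$, then $T$ does not embed into $X$.
\end{thm}

\begin{proof}
Suppose that $\theta d(t,u)\le\|\varphi(t)-\varphi(u)\|\le d(t,u)$ with $\theta>0$, and put $\eps=\theta/10$. Choose $n$ such that $s_\eps^nB_{X^*}$ and $s_\eps^nB_{X^{**}}$ are empty, an integer $m\ge2n/\eps$, and $N=m^m$.

For $1\le j\le N$ and $t\in\N^N$, let $v_j(t)=\varphi(t|j)-\varphi(t|j-1)$, viewed in $B_{X^{**}}$. Let $k_a(j)$ be the largest multiple of $m^a$ that is less than $j$. By Lemma \ref{jumps}, the average of
\[
\|\E_{k_a(j)}v_j-\E_{k_{a+1}(j)}v_j\|_\U
\]
over $0\le a<m$ and $1\le j\le N$ is at most $2\eps$. So there are $\ell=m^a$ and a multiple $r<N$ of $m\ell$ such that the block averages $b_i=\ell^{-1}\sum_{j=r+(i-1)\ell+1}^{r+i\ell}v_j$ satisfy
\begin{equation}\label{blocks}
\sum_{i=1}^m\|\E_{r+(i-1)\ell}b_i-\E_rb_i\|_\U\le2\eps m.
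\end{equation}

Now take variables $p\in\N^r$ and $t_1,u_1,\dots,t_m,u_m\in\N^\ell$, in this order, and write $\lim$ for the corresponding iterated limit. Put $t=(p,t_1,\dots,t_m)$ and $u=(p,u_1,\dots,u_m)$, and let $f\in B_{X^*}$ norm $\varphi(t)-\varphi(u)$. Almost everywhere $d(t,u)=2m\ell$, so
\[
\sum_{i=1}^m\lim f(b_i(t)-b_i(u))\ge2\theta m.
\]
Let $f_i=\E_{r+2i\ell}f$. The vectors $b_i(t)$ and $b_i(u)$ do not depend on the variables after $u_i$, and $f_{i-1}$ does not depend on $t_i$ or $u_i$. Also $(\E_rb_i)(t)=(\E_rb_i)(u)$. Therefore
\begin{align*}
\lim f(b_i(t)-b_i(u))
&\le2\|f_i-f_{i-1}\|_\U+\lim f_{i-1}(b_i(t)-b_i(u))\\
&\le2\|f_i-f_{i-1}\|_\U+2\|\E_{r+(i-1)\ell}b_i-\E_rb_i\|_\U.
\end{align*}
Summing, and using (\ref{blocks}) and Lemma \ref{jumps} for $f$, we get $2\theta\le8\eps$, which is false.
\end{proof}

\section{From large distances to small distances}\label{small}

In this section $Y\ne\{0\}$ is separable, and $(e_n,e_n^*)$ is a bounded biorthogonal system in $X\times X^*$ with $(e_n^*)$ weak$^*$-null. For $I\subseteq\N$ let $V_I$ be the span of $\{e_n:n\in I\}$. Paths are polygonal.

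\begin{defn}
Let $V$ be a linear subspace of $X$, $\kappa\ge1$ and $R>0$. A Lipschitz map $f:X\to Y$ is \emph{$(V,\kappa,R)$-steerable} if there is $\delta>0$ with the following property. Whenever $\|y-f(x)\|\ge R$, there is a path in $x+V$ starting at $x$, of length at most $\kappa\delta$, whose image under $f$ has diameter at most $R$, and whose endpoint $x'$ satisfies
\[
\|y-f(x')\|\le\|y-f(x)\|-\delta.
\]
\end{defn}

By iteration, for all $x$ and $y$ there is then a point $x'$ with
\begin{equation}\label{reach}
\|x'-x\|\le\kappa\|y-f(x)\|\quad\text{and}\quad\|y-f(x')\|<R.
\end{equation}
We will see that $R$ can be made as small as we please.

\begin{lem}\label{selector}
Let $I\subseteq\N$ be infinite and $\theta>0$. There is a Lipschitz map $\Gamma:X\to B_Y$, depending only on $(e_n^*(x))_{n\in I}$, with the following property. For all $x\in X$ and $u\in B_Y$ there is a path in $x+V_I$ starting at $x$, of length at most $\theta$, along which $\Gamma$ stays within $\theta$ of the segment $[\Gamma(x),u]$ and ends within $\theta$ of $u$.
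\end{lem}

\begin{proof}
Let $(y_n)$ be dense in $B_Y$. For $\alpha\in c_0$ put
\[
\Gamma_0(\alpha)=\sum_n\min\Big\{1,\ |\alpha_n|-2,\ 2-\sup_{l>n}|\alpha_l|\Big\}_+\,y_n.
\]
At most one term is nonzero, so $\Gamma_0$ is $2$-Lipschitz. Adding $4$ to a sufficiently late coordinate $\alpha_n$ makes $\Gamma_0$ equal to $y_n$.

Choose an integer $p\ge4/\theta$. Split the coordinates $(e_n^*(x))_{n\in I}$ into $p$ infinite sequences $\alpha^1,\dots,\alpha^p$ and $p-1$ numbers $\tau_i$. The points $\dist(\tau_i,2\Z)$ cut $[0,1]$ into intervals of lengths $\lambda_1,\dots,\lambda_p$, from left to right. Put $\Gamma(x)=\sum_i\lambda_i\Gamma_0(\alpha^i)$.

Given $x$ and $u$, pick $i$ with $\lambda_i\le1/p$ and bring $\Gamma_0(\alpha^i)$ within $\theta/2$ of $u$. Meanwhile $\Gamma$ moves by at most $\theta/2$. Then move the first $i-1$ cut points linearly to $0$ and the others linearly to $1$. This takes $\Gamma$ along a segment to $\Gamma_0(\alpha^i)$. The length of the path is bounded independently of $x$ and $u$, so it remains to replace $\Gamma(x)$ by $\Gamma(Nx)$ with $N$ large.
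\end{proof}

\begin{lem}\label{refine}
Let $f$ be $(V,\kappa,R)$-steerable, and let $I$ be an infinite set such that $e_n^*$ vanishes on $V$ for $n\in I$. For every $R'>0$ there is a $(V+V_I,10\kappa,R')$-steerable map $f'$ with $\|f'-f\|_\infty\le10R$.
\end{lem}

\begin{proof}
For a path $P$ in $V$ starting at $0$, let $|P|$ be its length and $v_P$ its endpoint. Define
\[
\Theta(x,y)=\inf_P\Big\{\frac{|P|}{2\kappa}+2\big(\diam f(x+P)-R\big)_++\|y-f(x+v_P)\|\Big\}.
\]
This function is Lipschitz. A path with $\diam f(x+P)\ge2R$ does no better than the trivial path and can be disregarded. Hence
\[
\|y-f(x)\|-2R\le\Theta(x,y)\le\|y-f(x)\|.
\]
For the remaining paths and a unit vector $u$, the convex function $t\mapsto\|f(x)+tu-f(x+v_P)\|$ is at most $2R$ at $0$ and at least $6R$ at $8R$. So it has slope at least $1/2$ on $[8R,\infty)$, and the same holds for $t\mapsto\Theta(x,f(x)+tu)$. Thus there is a Lipschitz function $\lambda(x,u)\in[8R,10R]$ such that, for $t\ge0$, we have $\Theta(x,f(x)+tu)\le8R$ if and only if $t\le\lambda(x,u)$. The formula
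\[
\Pi(x,tu)=f(x)+\min\{t,\lambda(x,u)\}\,u
\]
defines a Lipschitz map on $X\times10RB_Y$. Put $f'(x)=\Pi(x,10R\,\Gamma(x))$, with $\Gamma$ from Lemma \ref{selector}. We will choose a small $\delta'>0$ first and the parameter $\theta$ afterwards.

Let $y_0=f'(x)$ and $\|y-y_0\|\ge R'$. Let $y_1\in[y_0,y]$ be at distance $2\delta'$ from $y_0$. We claim that some path $P$ in $V$ satisfies
\[
|P|\le6\kappa\delta'\quad\text{and}\quad\Theta(x+v_P,y_1)\le8R.
\]
If $\|y_0-f(x)\|<R$, the trivial path works. Otherwise steerability gives $\Theta(x,y_0)\le\|y_0-f(x)\|-\delta/2$. A path within $\delta'\le\delta/4$ of this infimum has length at least $\delta/(4\Lip f)$, which we may assume exceeds $6\kappa\delta'$. Let $P$ be its initial part of length $6\kappa\delta'$. The remaining part shows that $\Theta(x+v_P,y_0)\le\Theta(x,y_0)-2\delta'\le8R-2\delta'$, and the claim follows.

Put $w_0=y_0-f(x)$ and $w_1=y_1-f(x+v_P)$. These lie in $10RB_Y$, and $\|w_1-w_0\|\le(2+6\kappa\Lip f)\delta'$. Moreover $\Pi(x,\cdot)=y_0$ on the segment $[10R\,\Gamma(x),w_0]$, and $\Pi(x+v_P,w_1)=y_1$. Starting from $x$, use Lemma \ref{selector} to bring $10R\,\Gamma$ near $w_0$. Next follow a translate of $P$, which does not change $\Gamma$. Finally bring $10R\,\Gamma$ near $w_1$. The whole path has length at most $6\kappa\delta'+2\theta$. Along it $f'$ stays within $C(\delta'+\theta)$ of $y_0$ and ends within $C\theta$ of $y_1$, where $C\ge1$ does not depend on $x$, $y$, $\delta'$ or $\theta$. It suffices to take $4C\delta'\le R'$ and $\theta=\delta'/C$.
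\end{proof}

\begin{prop}\label{upgrade}
Let $V_0=\bigcap_n\ker e_n^*$. If there is a $(V_0,\kappa,R)$-steerable map from $X$ to $Y$, then $Y$ is a uniform quotient of $X$.
\end{prop}

\begin{proof}
Call the map $f_0$. Split $\N$ into infinite sets $I_1,I_2,\dots$, and put $V_j=V_{j-1}+V_{I_j}$ and $R_j=100^{-j}R$. Lemma \ref{refine} gives $(V_j,10^j\kappa,R_j)$-steerable maps $f_j$ with $\|f_{j+1}-f_j\|_\infty\le10R_j$. Their limit $f$ is uniformly continuous, and $\|f-f_j\|_\infty\le11R_j$.

Let $\|y-f(x)\|\le R_j$. By (\ref{reach}) there are points $x_i$, $i\ge j$, with $\|y-f_i(x_i)\|<R_i$,
\[
\|x_j-x\|\le12\cdot10^j\kappa R_j\quad\text{and}\quad\|x_{i+1}-x_i\|\le11\cdot10^{i+1}\kappa R_i.
\]
They converge to a point $x'$ with $f(x')=y$ and $\|x'-x\|\le200\kappa R\,10^{-j}$.
\end{proof}

\section{Coordinates}\label{coordinates}

We use two kinds of coordinates. The first records a position in the tree.

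\begin{defn}
A \emph{tree system} with constant $D$ consists of a Banach space $E=(\sum_{u\in T}E_u)_{c_0}$ and a $D$-Lipschitz map $\Phi:T\to E$ such that $\Phi(t)_u=0$ unless $u\le t$, and
\[
\|\Phi(t)_u\|\ge8\,d(u,t)\qquad\text{if }u\le t\text{ and }|u|\ge\max\{2,|t|/2\}.
\]
Its \emph{elementary vectors} are the edges $\Phi(t)-\Phi(t^-)$.
\end{defn}

For the second, let $W_H$ be the space of functions on $\{0,1\}^H$ with the supremum norm, so that $W_0=\R$. Its \emph{elementary vectors} are the Haar functions. These are the constant $1$, of level $0$, and for $1\le l\le H$ and $a\in\{0,1\}^{l-1}$ the difference of the indicators of the cylinders $(a,0)$ and $(a,1)$, of level $l$. The elementary vectors of a $c_0$-sum are those of its summands.

\begin{prop}\label{model}
Suppose that $X$ is separable and that $T$ embeds into $X$. There is $D\ge1$ such that, for every sequence $(H_k)$ of nonnegative integers and every $\gamma>0$, there exist
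\begin{itemize}
\item tree systems $(E^i,\Phi^i)$, $i\ge1$, with constant $D$,
\item a bounded operator $A$ from $X$ into the $c_0$-sum of all the $E^i$ and all the $W_{H_k}$,
\item a bounded biorthogonal system $(e_n,e_n^*)$ with $(e_n^*)$ weak$^*$-null,
\end{itemize}
for which each elementary vector is within $\gamma$ of $Av$ for some $v\in\bigcap_n\ker e_n^*$ with $\|v\|\le D$.
\end{prop}

\begin{proof}
Let $\varphi:T\to X$ be Lipschitz with $\|\varphi(t)-\varphi(u)\|\ge4d(t,u)$, and let $f(t,u)\in B_{X^*}$ norm $\varphi(t)-\varphi(u)$.

Let $K_1$ be the set of pairs $k=(i,a)$ where $i\ge1$, $a\in T$ and $|a|\in\{1,2,4,\dots\}$, and put $N_k=3|a|$. Let $K_2$ index the given numbers $H_k$. Let $K_3$ be a further countably infinite set, with $H_k=0$ on it. Identify the disjoint union of the three sets with $\N$.

\emph{Step 1: Haar functions.} By Bourgain's theorem \cite{Bo}, $X$ is not superreflexive, and neither is any closed subspace $X_0$ of finite codimension. By James' theorem \cite{J}, there are arbitrarily long finite sequences $x_j\in B_{X_0}$ and $x_i^*\in B_{X_0^*}$ with $x_i^*(x_j)=1/2$ for $i\le j$ and $x_i^*(x_j)=0$ for $i>j$. Ordering $\{0,1\}^H$ lexicographically, we get an operator $X_0\to W_H$ of norm at most $2$ under which every Haar function has a preimage of norm at most $4$.

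We can therefore choose, one pair $(k,n)\in(K_2\cup K_3)\times\N$ at a time, operators $R_{k,n}:X\to W_{H_k}$ of norm at most $6$ and vectors $v_{k,n}(h)$ of norm at most $4$ such that, for Haar functions $h$,
\[
R_{k,n}v_{k,n}(h)=h,\qquad R_{k,n}v_{k',n'}(h)=0\ \text{ if }(k,n)\ne(k',n').
\]
Indeed, let $F$ be the span of the earlier vectors. Take $X_0$ inside the kernels of the earlier operators and of a finite $2$-norming set for $F$. The projection of $F\oplus X_0$ onto $X_0$ has norm at most $3$, and we extend by the Hahn--Banach theorem.

\emph{Step 2: stabilization.} For $k\in K_1$, the vectors and functionals \emph{of index $k$} are the $\varphi(t)$ and $f(t,u)$ with $t,u\in T_{N_k}$. Their parameters are the entries of $t$ and $u$. For other $k$ they are the $v_{k,n}(h)$ and the coordinates of $R_{k,n}$, with parameter $n$. Fix a dense sequence in $X$. An \emph{expression of rank $p$} is the value of a functional of index at most $p$ at a vector of index at most $p$, or at one of the first $p$ points of the dense sequence. Viewed as functions of their parameters, these expressions are bounded and finite in number.

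Let $0<\gamma'<1$ and $\gamma_p=2^{-p}\gamma'$. There is a set $M=\{\mu_1<\mu_2<\cdots\}$ such that for every $p$:
\begin{quote}
an expression of rank $p$ with parameters in $M$ changes by at most $\gamma_p$ if its parameters in $M\cap[\mu_p,\infty)$ are moved within that set, keeping all equalities and order relations between parameters.
\end{quote}
To see this, suppose that $\mu_1,\dots,\mu_{p-1}$ and an infinite set above them have been chosen. Apply Ramsey's theorem in that set to each expression, each order pattern, and each assignment of values among $\mu_1,\dots,\mu_{p-1}$ to some of the parameters. Let $\mu_p$ be the minimum of the resulting set, and continue inside it.

\emph{Step 3: differences.} Consider all pairs $o=(k,s)$ with $k\in K_1$ and $\emptyset\ne s\in T_{N_k}$, together with all indices $o=k\notin K_1$. Give them distinct numbers $\nu(o)\ge k$ that increase along branches, and put $o^j=\mu_{4\nu(o)+j}$ for $j=0,1,2,3$.

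Let $k\in K_1$ and $t\in T_{N_k}$. Let $t^j$ be the sequence with entries $(k,u)^j$, $\emptyset\ne u\le t$. For $\emptyset\ne s\le t$, let $t^j_s$ agree with $t^1$ at the places $u<s$ and with $t^j$ at the others. Define
\[
\phi_k(t)=\varphi(t^1)-\varphi(t^3),\qquad f_{k,s,t}=f(t^1,t^2_s)-f(t^0_s,t^1).
\]
For $k\notin K_1$ define
\[
v_k(h)=v_{k,k^1}(h)-v_{k,k^3}(h),\qquad R_k=R_{k,k^1}-R_{k,k^0}.
\]
Then $R_kv_l(h)=\delta_{kl}h$. In each difference, the second term comes from the first by moving parameters within their groups $\{o^0,o^1,o^2,o^3\}$. Step 2 gives the following.
\begin{enumerate}
\item[(a)] A new functional of index $k$ has absolute value at most $2\gamma_{\max(k,l)}$ at a new vector of index $l\ne k$. Here we move the parameters of the one with the larger index.
\item[(b)] If $s\not\le u$, then $|f_{k,s,t}(\phi_k(u))|\le2\gamma_k$, since $\phi_k(u)$ uses none of the groups in which the parameters of the functional move.
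\item[(c)] We have $|f_{k,s,t}(\varphi(t^3))|\le\gamma_k$, and $f(t^0_s,t^1)(\varphi(t^1))$ is within $\gamma_k$ of $f(t^1,t^2_s)(\varphi(t^2_s))$. Hence
\[
f_{k,s,t}(\phi_k(t))\ge\|\varphi(t^1)-\varphi(t^2_s)\|-2\gamma_k\ge8\,d(s,t).
\]
\item[(d)] If $p=\nu(k,s)$, then $|f_{k,s,t}|\le\gamma_p$ at the first $p$ points of the dense sequence. The same holds for the coordinates of $R_k$ with $p=\nu(k)$.
\end{enumerate}

Let $Ax$ have the components $(f_{k,s,t}(x))_{t\ge s}\in\ell_\infty$, one for each pair $(k,s)$, and $R_kx$ for $k\in K_2$. Then $\|A\|\le12$, and by (d) the values of $A$ lie in the $c_0$-sum. Let $(e_n,e_n^*)$ enumerate the pairs $(v_k(1),R_k)$, $k\in K_3$. By (d), $(e_n^*)$ is weak$^*$-null. Let $\Psi_k(t)$ be $A\phi_k(t)$ with all components erased except the $(k,s)$ with $s\le t$. By (a) and (b),
\[
\|\Psi_k(t)-A\phi_k(t)\|\le\gamma'\quad(k\in K_1),\qquad\|h-Av_k(h)\|\le\gamma'\quad(k\in K_2).
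\]
If $v$ is one of these vectors $\phi_k(t)$ or $v_k(h)$, then $\sum_n|e_n^*(v)|\le2\gamma'$ by (a). So $v-\sum_ne_n^*(v)e_n$ lies in $\bigcap_n\ker e_n^*$ and is within $16\gamma'$ of $v$.

\emph{Step 4: gluing.} We glue over dyadic ranges of heights, in the spirit of \cite{Ba,BKL}. For $a\le t$, let $t_a$ consist of the entries of $t$ in positions $|a|+1,\dots,\min\{|t|,4|a|\}$. Put
\[
\Phi^i(t)=\sum_{a\le t,\ (i,a)\in K_1}\Psi_{(i,a)}(t_a).
\]
Let $E^i_u$ be the $\ell_\infty$-sum of the components $((i,a),u_a)$ with $a<u$ and $|u|\le4|a|$. There are at most two of them, and each edge of $\Phi^i$ is a sum of at most two edges of the maps $\Psi_k$. If $u\le t$ and $|u|\ge\max\{2,|t|/2\}$, choose $a$ with $|a|<|u|\le2|a|$. Then $|t|\le4|a|$, and (c) gives $\|\Phi^i(t)_u\|\ge8d(u,t)$. So for $\gamma'$ small enough all the requirements hold, with $D$ depending only on $\Lip\varphi$.
\end{proof}

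\section{Cells}\label{cells}

Our map will be a sum of maps that we call cells. A cell is given a capacity $c$ and returns a vector $g\in Y$ and two numbers. The number $\sigma$ is unused capacity, which will be passed to the next cell. The number $\rho$ is positive only where $g$ is locally constant, and will keep the sum Lipschitz. The tree provides the main alternative: either $g$ can be moved in every direction, or $\sigma$ can be increased while $g$ hardly moves.

Fix a tree system $(E,\Phi)$ with constant $D\ge1$. Let $W$ be the $c_0$-sum of the spaces $W_{4|u|}$ over $(u,n)\in T\times\Z$, and put
\begin{equation}\label{cellspace}
Z=E\oplus_\infty W\oplus_\infty W\oplus_\infty c_0(\Z).
\end{equation}
A \emph{state} is a pair $(c,z)\in[0,\infty)\times Z$, and states carry the maximum metric. A \emph{move} adds to $z$ a finite linear combination of elementary vectors. Its \emph{cost} is the sum of the absolute values of the coefficients. Primes denote values after a move.

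\begin{prop}\label{cell}
There is $L\ge1$, depending only on $D$, with the following property. For every separable $Y\ne\{0\}$ and $0<\eta\le1/100$ there are $L$-Lipschitz maps $g$, $\sigma$, $\rho$ on the states, with values in $Y$, $\R$, $\R$, such that:
\begin{enumerate}
\item[(P1)] $0\le\sigma,\rho\le c$ and $2\|g\|\le c-\sigma$, and $g$ is locally constant on $\{\rho>0\}$.
\item[(P2)] If $\|y\|\le c/2$, a move of cost at most $L(c+1)/\eta$ gives $\sigma'=0$ and $\|g'-y\|\le L$.
\end{enumerate}
Moreover, let $r\ge1/\eta$ and $c\ge Lr$. Each of the following is achieved by a move of cost at most $Lr/\eta$ with $|\sigma'-\sigma|\le Lr$.
\begin{enumerate}
\item[(P3)] If $c$ is also replaced by $c'$, where $|c'-c|\le r$ and $\sigma+c'-c\ge r/2$, we can have $\|g'-g\|\le L\eta r$ and $\sigma'\ge\sigma+c'-c-r/2$.
\item[(P4)] If $\sigma\ge Lr$ and $\rho\le c/2$, we can have $\|g'-g\|\le L\eta r$ and $r\le\rho'-\rho\le Lr$.
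\item[(P5)] If $\sigma\ge Lr$, then either we can have $\|g'-g\|\le L\eta r$ and $\sigma'\ge\sigma+r/L$, or for every $y\in rB_Y$ we can have $\|g'-g-y\|\le L\eta r$.
\end{enumerate}
\end{prop}

We first define the three maps. Throughout, $C$ denotes constants that depend only on $D$, and in particular not on $\eta$. The number $L$ is chosen last, large compared with all of them. Write $z=(x,w^1,w^2,\zeta)$.

\subsection*{Reading a point of the tree}
Let $\overline T$ be the metric tree obtained by filling in the edges of $T$. The notation $|\tau|$, $\tau|\theta$ and $\le$ extends to it. Let $(y_n)$ be dense in $B_Y$. Define $q:\overline T\to Y$ to be affine on edges, with $q(\emptyset)=0$ and $q(t,n)=q(t)+\eta y_n$. It is $\eta$-Lipschitz.

List $T$ in a sequence in which ancestors come first, and let $\preceq$ be the order of the list. For $a\ne\emptyset$ put
\[
P_a(t)=\sup_{u\succeq a}\|x_u-\Phi(t)_u\|,\qquad
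\bar P_a(t)=\max\Big\{P_a(t),\ \sup_{u\succeq a,\ n\in\Z,\ \nu=1,2}\|w^\nu_{u,n}\|\Big\},
\]
and put $P_\emptyset=\bar P_\emptyset=\infty$. Define
\[
e(t)=2+\max_{a\le t}\big(\min\{P_a(t),40c\}-d(a,t)\big),
\]
and define $\bar e(t)$ in the same way from $\bar P_a$. Thus $e(t)$ measures how far $x$ is from $\Phi(t)$, with old errors discounted. Both functions are $C$-Lipschitz in the state. We have $2\le e\le\bar e\le40c+2$ and $|t|\ge40c+2-e(t)$. Also
\begin{equation}\label{noise}
a\le t,\quad e(t)+d(a,t)<40c\quad\Longrightarrow\quad P_a(t)\le e(t)-2+d(a,t),
\end{equation}
and likewise with bars. Put
\[
m=\inf_{t\in T}\big(\|q(t)\|+\bar e(t)\big)\in[2,40c+2],\qquad U=\{m<3c\}.
\]

The basic move is \emph{climbing $n$ steps from $t$ along $y$}, where $n\ge1$ and $\|y\|\le\eta n$. Choose $t'\ge t$ with $|t'|=|t|+n$ and $\|q(t')-q(t)-y\|\le1$. Take the first new vertex so late in the list that all components of $x-\Phi(t)$, $w^1$, $w^2$ from there on have norm at most $1$. Then add $\Phi(t')-\Phi(t)$ to $x$. This costs $n$ and has norm at most $Dn$. Since $x'-\Phi(t')=x-\Phi(t)$,
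\begin{equation}\label{climb}
e'(t')\le\max\{e(t)-n,3\},\qquad\bar e'(t')\le\max\{\bar e(t)-n,3\}.
\end{equation}

For a state in $U$, call $t$ \emph{visible} if $e(t)<10c$, and \emph{good} if $\bar e(t)<3c$. Good vertices exist. For visible $t$ let $\hat t=t|(|t|-e(t))\in\overline T$.

\begin{lem}\label{read}
On $U$, the points $\hat t$ form a bounded chain. Its supremum $\tau$ depends only on $c$ and $x$, is locally $C$-Lipschitz, and satisfies $d(\tau,t)\le3e(t)$ for visible $t$. Only the vertices with $e(t)<9c$ are needed in the supremum.
\end{lem}

\begin{proof}
Let $t_1,t_2$ be visible and $e_i=e(t_i)$. We claim that
\begin{equation}\label{separation}
d(t_1,t_2)\le(e_1+e_2)/2.
\end{equation}
Put $\ell=\lfloor(e_1+e_2+2)/6\rfloor$, so that $\ell\le(e_1+e_2)/4<5c$. Since $|t_i|>30c+2$, the vertex $t_i$ has an ancestor $a_i$ at distance $\ell$, and $|a_i|\ge\max\{2,|t_i|/2\}$. We may assume that $a_2\preceq a_1$. By (\ref{noise}),
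\[
\|\Phi(t_1)_{a_1}-\Phi(t_2)_{a_1}\|\le e_1+e_2-4+2\ell<8\ell\le\|\Phi(t_1)_{a_1}\|.
\]
So $\Phi(t_2)_{a_1}\ne0$, which forces $a_2\le a_1\le t_2$ and $d(t_1,t_2)\le2\ell$. This proves (\ref{separation}).

By (\ref{separation}), the last common ancestor of $t_1$ and $t_2$ has height at least $(|\hat t_1|+|\hat t_2|)/2$, so $\hat t_1$ and $\hat t_2$ are comparable. Also $|\hat t_2|\le|t_1|+(e_1-e_2)/2$. Hence $|\tau|\le|t_1|+e_1/2$ and $d(\tau,t_1)\le3e_1$. Taking $t_1$ good, we see that $\hat t_2\le\hat t_1$ when $e_2\ge9c$.

Consequently, for two sufficiently close states the suprema can be taken over the same vertices. If $e$ differs by at most $\lambda$ between the two states, then each $\hat t$ moves by at most $\lambda$, and so does $|\tau|$. Thus $\tau$ moves by at most $3\lambda$.
\end{proof}

\subsection*{Staircases}
For $w\in W_H$ and $0\le l\le H$, let $N_l(w)$ be the supremum norm of the conditional expectation of $w$ given the first $l$ coordinates. It is nondecreasing in $l$. On $U$ define, for $\nu=1,2$ and $j\in\Z$,
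\[
\Delta^\nu_j=1+\sup\big\{N_l(w^\nu_{u,j-l})-l-2d(u,\tau):u\in T,\ d(u,\tau)\le20c,\ 0\le l\le4|u|\big\}.
\]
Taking $l=0$ and $u$ nearest to $\tau$ shows that $\Delta^\nu_j\ge0$. Let $t$ be good. Every $u$ in the supremum has $d(u,t)\le d(u,\tau)+3\bar e(t)<29c$, so $|u|>8c$. Applying (\ref{noise}) to the last common ancestor of $u$ and $t$, we find that the term indexed by $(u,l)$ is at most
\[
4\bar e(t)-2-l-d(u,\tau).
\]
Thus only terms with $l+d(u,\tau)<12c$ matter, and for them both upper constraints are strict. It follows that $\Delta^\nu_j$ is locally $C$-Lipschitz, that $\Delta^\nu_j\le4\bar e(t)-1$, and that $\Delta^\nu_{j+1}\ge\Delta^\nu_j-1$.

Fix $0<\alpha\le1/32$, depending only on $D$, so that the functions
\[
S^\nu_j=2j+\alpha\Delta^\nu_j
\]
are locally Lipschitz on $U$ with constant $1/(200D)$. Then, for good $t$,
\begin{equation}\label{schedule}
S^\nu_{j+1}\ge S^\nu_j+1,\qquad0\le S^\nu_j-2j\le\alpha(4\bar e(t)-1).
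\end{equation}

The second basic move is \emph{widening the step $j$ of $S^\nu$ by $b\ge0$}. Take $(u,l)$ within $1$ of the supremum in $\Delta^\nu_{j+1}$. Add to $w^\nu_{u,j+1-l}$ a multiple $\pm(b/\alpha+1)$ of a Haar function of level $l$, chosen so that $N_l$ increases by $b/\alpha+1$. This component enters $\Delta^\nu_j$ only through $N_{l-1}$, which does not change, and does not enter it at all if $l=0$. So, provided the new state is in $U$, the move increases $S^\nu_{j+1}$ by at least $b$ and changes none of $S^\nu_j$, $S^{3-\nu}$ and $\tau$.

For $\theta\in\R$ put
\[
\psi^\nu(\theta)=\max_j\min\{j,\ j+2\theta-S^\nu_j\},\qquad
\varrho^\nu(\theta)=\max_j\min\{2\theta-S^\nu_j,\ S^\nu_{j+1}-1-2\theta\}.
\]
The staircase $\psi^\nu$ equals $j$ when $S^\nu_j\le2\theta\le S^\nu_{j+1}-1$, and is affine between these steps. We call the two numbers in the last minimum the \emph{lower} and \emph{upper gap} at $j$. We have $\varrho^\nu\ge-1/2$, and $|\psi^\nu(\theta)-j|\le1/2$ if $j$ attains $\varrho^\nu(\theta)$. Let
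\[
h=|\tau|,\qquad G=q\big(\tau|\psi^1(h)\big).
\]
By (\ref{schedule}) and Lemma \ref{read}, for good $t$,
\begin{equation}\label{lag}
\theta-2\bar e(t)\le\psi^\nu(\theta)\le\theta,\qquad\|G-q(t)\|\le5\eta\,\bar e(t),\qquad\|G\|\le m.
\end{equation}
Since $h>34c$, the first estimate also shows that $G$ is well defined. It is locally $C\eta$-Lipschitz on $U$.

\subsection*{The three maps}
Put
\[
\xi=\sum_{k\in\Z}\Big(\dist(\zeta_k,2^{k+2}\Z)-8\dist\big(c,[2^{k-1},2^k]\big)\Big)_+.
\]
The $k$th term vanishes unless $4c/5<2^k<4c$. So $\xi$ is $C$-Lipschitz and $0\le\xi\le16c$. Each term can be lowered to $0$ at unit speed, and a term with $c\in[2^{k-1},2^k]$ can be raised at unit speed to $2^{k+1}$. Hence $\xi$ can be \emph{reset} to any $\xi'\in[0,\max\{\xi,2c\}]$ at cost $|\xi'-\xi|$. This affects nothing defined so far.

Let $\pi(y,\lambda)$ be the radial projection of $y$ onto $\lambda B_Y$. It is $2$-Lipschitz in $y$ and $1$-Lipschitz in $\lambda$. Define
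\[
s=c-\xi-m,\qquad\bar\sigma=c-\frac{m+(\xi-c)_+}{200},\qquad\sigma=\min\{\xi,\bar\sigma\}_+.
\]
Then $\bar\sigma\ge0$ if $c\ge1$, and $\sigma=\xi$ if $s\ge0$. On $U$ put
\[
g=\pi\big(G,\psi^2(s)_+\big),\qquad
\rho=\min\Big\{c,\ \max\big\{0,\,-s,\,\min\{\varrho^1(h),\varrho^2(s)\}\big\}\Big\},
\]
and off $U$ put $g=0$ and $\rho=c$. Note that $g=0$ whenever $s\le0$. On the open set $\{m>2c\}$ we have $g=0$ and $\rho=c$, and this set together with $U$ covers all states. So $g$, $\sigma$ and $\rho$ are $C$-Lipschitz.

The next lemma turns a decrease of $m$, or an increase of $c$, into unused capacity.

\begin{lem}\label{hold}
Consider two states with the same $\zeta$ and with $c,c'\ge1$. Put $\delta=m-m'$, and let $0\le b\le\xi+c'-c+\delta$. If $s>0$, assume that both states are in $U$ and that each $S^2_j$ differs by at most $2b$ between them. Then $\xi$ can be reset in the second state so that
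\[
\sigma'\ge\sigma+c'-c+\min\{\delta-b,\ \delta/200\},
\]
and so that $g'=g=0$ if $s\le0$, while $g'=\pi(G',\psi^2(s)_+)$ if $s>0$. The cost and $|\sigma'-\sigma|$ are at most $C(|c'-c|+|\delta|+b)$.
\end{lem}

\begin{proof}
Let $s>0$. The new staircase takes the old value $\psi^2(s)$ at some $s'\in[s-b,s+b]$. If $s'<0$, replace it by $0$; this keeps the positive part of the value. Set $\xi'=c'-m'-s'$. Then $\xi+c'-c+\delta-b\le\xi'\le c'$, and $\sigma=\xi$, $\sigma'=\xi'$.

Let $s\le0$. In the second state, reset $\xi$ to the nearest point of the interval
\[
\big[\min\{\xi+c'-c+\delta,\ c'\},\ \ c'+(\xi-c)_+\big],
\]
where $\xi$ denotes the value in the first state. Then $s'\le0$ and $c'\ge\bar\sigma'\ge\bar\sigma+c'-c+\delta/200$, which gives the bound on $\sigma'$. In both cases $\xi'$ is within $C(|c'-c|+|\delta|+b)$ of $\xi$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
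(P1) If $g\ne0$, then $\|g\|\le\min\{m,s\}\le(c-\xi)/2$ by (\ref{lag}). Let $\rho>0$. If $s<0$, then $g=0$ nearby. Otherwise the state is in $U$ and $\varrho^1(h),\varrho^2(s)>0$. Then $\psi^1(h)$ and $\psi^2(s)$ are locally constant, and $\psi^1(h)<h$. As $\tau$ is continuous, $G$ and $g$ are locally constant.

(P2) Climb $\lceil c/\eta\rceil+1$ steps from the root along $y$, and reset $\xi$ to $0$. Then $\sigma'=0$ and $\bar e'(t')\le3$. If $c\le10$, we are done by (P1). Otherwise $m'\le c/2+4$ and $s'\ge c/2-4$. By (\ref{lag}), $\|G'-y\|\le2$ and $\|g'-y\|\le14$.

From now on $r\ge1/\eta\ge100$ and $c\ge Lr$. If $m\le2c$, and in particular if $s>0$, then all states within distance $Cr$ belong to $U$. So the local Lipschitz bounds apply to changes of that size.

(P3) Choose $t$ with $\|q(t)\|+\bar e(t)\le m+1$. Replacing $c$ by $c'$ raises $\bar e(t)$ by at most $40r$. Climb $\lceil40r\rceil$ steps from $t$ along $0$. By (\ref{climb}), $m'\le m+3$. The state has moved by at most $41Dr$, so $|m'-m|\le Cr$ and Lemma \ref{hold} applies with $b=r/8$. It gives the estimates for $\sigma'$. If $s>0$, then $\|g'-g\|\le2\|G'-G\|\le C\eta r$.

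(P4) Since $\rho\le c/2$, we have $m\le2c$, $-s\le c/2$ and $\xi\le3c/2$. If $\rho=-s$, raise $\xi$ by $r$. Otherwise $\rho=\min\{\varrho^1(h),\varrho^2(s)\}_+$. Let $j_1$ and $j_2$ attain $\varrho^1(h)$ and $\varrho^2(s)$. The four corresponding gaps are at least $\rho-1/2$. We increase each of them by at least $r+1$, with moves of total cost at most $Cr$.

Choose $t$ with $e(t)<9c$ and $|\hat t|\ge h-1$, and climb $n=\lceil r\rceil$ steps from $t$ along $0$. By (\ref{climb}), $t'$ is visible and $h$ increases by at least $n-2$. So the lower gap at $j_1$ increases by at least $2n-4-n/200\ge r+1$. Widening the step $j_1$ of $S^1$ by $Cr$ takes care of the upper gap. Next let $s'$ be the number at which the lower gap at $j_2$ exceeds its original value by $r+1$. Then $|s'-s|\le Cr$. Widening the step $j_2$ of $S^2$ by $Cr$ takes care of the upper gap at $s'$. Finally reset $\xi$ to $c-m'-s'$. This is possible, since that number is within $Cr$ of $\xi\in[Lr,3c/2]$.

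Now $\rho'\ge\rho+r$. The radius $\psi^2(s)_+$ has changed by at most $1/2$, and $G$ by at most $C\eta r$. The upper bounds for the changes of $\sigma$ and $\rho$ hold because these maps are $C$-Lipschitz.

(P5) Choose $t$ with $\|q(t)\|+\bar e(t)\le m+1$. We use the first of the following cases that applies. Cases 1 to 3 give the first alternative.

\emph{Case 1: $\xi\ge c+r$.} Lower $\xi$ by $r$. Then $g'=g=0$, and $\sigma=\bar\sigma$ increases by $r/200$.

\emph{Case 2: $\bar e(t)\ge2r$.} Climb $\lceil r\rceil$ steps from $t$ along $0$. Then $r-2\le m-m'\le Cr$. Apply Lemma \ref{hold} with $b=r/8$, as in (P3).

\emph{Case 3: $\|q(t)\|\ge s_++3r$.} Climb $\lceil r/\eta\rceil$ steps from $t$ along $y=-rq(t)/\|q(t)\|$. Then $\bar e'(t')\le3$ and $m'\le m-r+3$. If $s\le0$, scale the move down so that $m'=m-r+3$, and apply Lemma \ref{hold} with $b=0$. If $s>0$, both states are in $U$, and (\ref{lag}) gives
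\[
\|G-q(t)\|\le10\eta r,\qquad\|G'-q(t)-y\|\le2,\qquad m'\ge\|G'\|\ge m-4r.
\]
By (\ref{schedule}), Lemma \ref{hold} applies with $b=r/8$. The vectors $q(t)$ and $q(t)+y$ have the same radial projection onto the ball of radius $\psi^2(s)_+\le s$. Hence $\|g'-g\|\le C\eta r$.

\emph{Case 4: none of the above.} Then $m\le s_++5r$. If $s\le0$, this gives $s=c-\xi-m\ge-6r$. So in any event $s\ge-6r$ and $m\le s+11r$, and the state is in $U$. By (\ref{lag}), $\psi^2(s)\ge\|G\|-15r$, and so $\|g-q(t)\|\le16r$.

Given $y\in rB_Y$, climb $\lceil17r/\eta\rceil$ steps from $t$ along $g+y-q(t)$, and lower $\xi$ by $16r$. Then $\bar e'(t')\le3$ and $m'\le m+2r<3c$, and
\[
s'\ge s+14r\ge m'+r.
\]
By (\ref{lag}) the new radius is at least $s'-6\ge\|G'\|$. Thus $g'=G'$ and $\|g'-g-y\|\le2\le2\eta r$. Finally $\sigma'=\xi-16r$, while $\bar\sigma\ge c-m-r\ge\xi-7r$ gives $\xi-7r\le\sigma\le\xi$. This is the second alternative.
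\end{proof}

\section{Chains of cells}\label{chains}

Let $(E^i,\Phi^i)$, $i\ge1$, be tree systems with constant $D$. Let $Z_i$ be the corresponding spaces (\ref{cellspace}), and put
\[
\mathcal Z=\R\oplus_\infty\Big(\sum_{i\ge1}Z_i\Big)_{c_0}.
\]
Moves in $\mathcal Z$ and their costs are defined as before.

\begin{prop}\label{chain}
There is $M$, depending only on $D$, such that every separable $Y\ne\{0\}$ admits an $M$-Lipschitz map $F:\mathcal Z\to Y$ with the following property. For every $z\in\mathcal Z$ and every unit vector $y\in Y$, there are $\lambda\in[1,M]$ and a move of cost at most $M$ after which
\[
\|F'-F-\lambda y\|\le\lambda/2.
\]
\end{prop}

With $L$ from Proposition \ref{cell}, put
\[
\eps=\frac1{100L^2},\qquad\eta=\eps^{12},\qquad r_n=\eps^{-12-4n}\quad(n=0,1,2,3).
\]
For $z=(\theta,z_1,z_2,\dots)$, let $g_i$, $\sigma_i$, $\rho_i$ be the values of the $i$th cell at the state $(c_i,z_i)$, where
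\[
c_1=|\theta|,\qquad\rho_0=\infty,\qquad c_{i+1}=\eps\min\{\sigma_i,\rho_{i-1}\}.
\]
Define $F=\sum_{i\ge1}g_i$ and $F_j=\sum_{i<j}g_i$. By (P1), $2\|g_i\|\le c_i-c_{i+1}$, so
\begin{equation}\label{tail}
\|F-F_j\|\le c_j/2.
\end{equation}

\begin{lem}\label{lipschitz}
The map $F$ is $(2L+1)$-Lipschitz.
\end{lem}

\begin{proof}
Since $\eps L\le1$, induction shows that each $c_i$ is $1$-Lipschitz on $\mathcal Z$, and that $g_i$, $\sigma_i$, $\rho_i$ are $L$-Lipschitz. Take two points at distance $\lambda$ at which $F$ differs, and let $i$ be the first index for which $g_i$ differs. By (P1), $\rho_i$ vanishes somewhere on the segment between them, and so does $c_{i+2}$. Thus $c_{i+2}\le\lambda$ at both points. The terms $g_i$ and $g_{i+1}$ contribute at most $2L\lambda$ to the difference, and by (\ref{tail}) the later terms contribute at most $\lambda$.
\end{proof}

\begin{lem}\label{step}
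Let $j\ge2$, $r_0\le r\le r_2$ and $R=r/\eps^2$. Suppose that $\sigma_{j-1}\ge R/\eps$, and let $\|y\|=1$. There is a move in the cells before the $j$th, of cost at most $3LR/\eta$, after which $|c_j'-c_j|\le2L\eps R$ and one of the following holds:
\begin{enumerate}
\item[(a)] $c_j'\ge c_j+r$ and $\|F_j'-F_j\|\le\eps r_0$;
\item[(b)] $\|F_j'-F_j-Ry\|\le\eps r_0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $j=2$ or $\rho_{j-2}>c_{j-2}/2$, then $\rho_{j-2}\ge c_{j-1}$, so $c_j=\eps\sigma_{j-1}$ whatever $z_{j-1}$ is. In that case no preparation is needed. Otherwise apply (P4) at scale $r/\eps$ to the cell $j-2$, which is allowed since $c_{j-2}\ge\sigma_{j-2}\ge\sigma_{j-1}$. This raises $\rho_{j-2}$ by an amount between $r/\eps$ and $Lr/\eps$, and changes $c_{j-1}$ by at most $Lr$. Compensate in the cell $j-1$ by (P3) at scale $Lr$. Then $\sigma_{j-1}$ has changed by at most $L^2r$.

Now apply (P5) at scale $R$ to the cell $j-1$. In total, $\sigma_{j-1}$ changes by at most $2LR$, which gives the bound on $|c_j'-c_j|$. The errors in $g_{j-2}$ and $g_{j-1}$ add up to at most
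\[
3L\eta R\le3L\eps^{-10}\le\eps r_0.
\]
In the first alternative of (P5), $\sigma_{j-1}$ has increased by at least $R/L-L^2r\ge r/\eps$, and we get (a). The second alternative gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
Let $j$ be the first index with $c_j\le r_3$. Unprimed quantities will refer to the initial point. Suppose that moves in the variables before $z_j$ have produced $F_j'$ and $c_j'\le2r_3$. Using (P2) in the cell $j$, we can then bring $F-F_j$ within $L$ of any vector of norm at most $c_j'/2$. So by (\ref{tail}), for any $\lambda$ we can finish, at bounded cost, with
\begin{equation}\label{finish}
\|F'-F-\lambda y\|\le\Big(\|F_j'-F_j-\lambda y\|-\frac{c_j'-c_j}2\Big)_++L.
\end{equation}

\emph{Case 1: $j=1$.} Increase $|\theta|$ by $r_0$, and use (\ref{finish}) with $\lambda=r_0/4$.

\emph{Case 2: $j\ge2$ and $\sigma_{j-1}\ge r_0/\eps^3$.} Apply Lemma \ref{step} with $r=r_0$. Use (\ref{finish}) with $\lambda=r_0/4$ in case (a), and with $\lambda=r_0/\eps^2$ in case (b). The errors are at most $L$ and $\eps r_0+L\eps\lambda+L$ respectively, and both are at most $\lambda/2$.

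\emph{Case 3: $j\ge2$ and $\sigma_{j-1}<r_0/\eps^3$.} Then $c_j\le\eps^2r_1$. We first try to increase $c_{j-1}$. If $j=2$, increase $|\theta|$ by $r_2$. If $j\ge3$, then $\sigma_{j-2}\ge c_{j-1}>r_3$, and we apply Lemma \ref{step} to the index $j-1$ with $r=r_2$.

Suppose that this gives (b), and let $\lambda=r_2/\eps^2$. The capacity $c_{j-1}$ changes by at most $2L\eps\lambda$, so $g_{j-1}$ and $\sigma_{j-1}$ change by at most $2L^2\eps\lambda$. Hence $c_j\le\eps\lambda$ both before and after the move. By (\ref{tail}),
\[
\|F'-F-\lambda y\|\le\eps r_0+2L^2\eps\lambda+\eps\lambda\le\lambda/2,
\]
and we are done.

Otherwise $c_{j-1}$ has increased by some $a\in[r_2,r_2/\eps^2]$. Since $r_3\ge La$, we may apply (P3) at scale $a$ to the cell $j-1$. After this, $F_j$ has moved by at most $2\eps r_0$ in total, and $\sigma_{j-1}$ lies between $r_2/2\ge r_1/\eps^3$ and $r_3$. Apply Lemma \ref{step} to the index $j$ with $r=r_1$. Then $c_j'\le2r_3$. In case (a) we have $c_j'\ge r_1$, and (\ref{finish}) with $\lambda=r_1/4$ gives an error of at most $L$. In case (b), (\ref{finish}) with $\lambda=r_1/\eps^2$ gives an error of at most $3\eps r_0+\eps^2r_1+L$. Both are at most $\lambda/2$.

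All the costs and all the values of $\lambda$ are bounded in terms of $L$. With Lemma \ref{lipschitz}, this completes the proof.
\end{proof}

\section{Main result}\label{main}

\begin{thm}\label{dichotomy}
For a separable Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] Every separable Banach space is a uniform quotient of $X$.
\item[(ii)] $c_0$ is a uniform quotient of $X$.
\item[(iii)] $c_0$ is a coarse quotient of $X$.
\item[(iv)] The countably branching tree $T$ embeds into $X$.
\item[(v)] $\Sz(X)>\omega$ or $\Sz(X^*)>\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (i) implies (ii). That (ii) implies (iii) follows from the large distance principles \cite[Lemmas 3.1 and 3.2]{LR}. Proposition \ref{embed} and Theorem \ref{converse} show that (iv) and (v) are equivalent.

For (iii)$\Rightarrow$(iv) we lift the tree, as in \cite{BZ}. Define $J:T\to c_0(T)$ by $J(t)_u=d(u,t)+1$ if $u\le t$, and $J(t)_u=0$ otherwise. Then $d(t,u)/2\le\|J(t)-J(u)\|\le d(t,u)$. Let $f:X\to c_0(T)$ be a coarse quotient map with constant $K$. Subdividing segments gives a constant $B$ with $\|f(x)-f(x')\|\le B\|x-x'\|+B$. Fix $N\ge4(2K+B)$. By induction on $|t|$, choose $\varphi(t)\in X$ with $\|f(\varphi(t))-NJ(t)\|\le K$ and with $\|\varphi(t)-\varphi(t^-)\|$ bounded independently of $t$. Then $\varphi$ is Lipschitz, and for $t\ne u$,
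\[
B\|\varphi(t)-\varphi(u)\|\ge\frac N2d(t,u)-2K-B\ge\frac N4d(t,u).
\]

Finally assume (iv), and let $Y\ne\{0\}$ be separable. Take $D$ from Proposition \ref{model} and then $M$ from Proposition \ref{chain}. Apply Proposition \ref{model} with $\gamma=1/(4M^2)$, choosing the numbers $H_k$ so that the target of $A$ is the space $\mathcal Z$ of Section \ref{chains}. Put $f=F\circ A$, which is Lipschitz, and $V_0=\bigcap_n\ker e_n^*$.

Let $\|y_0-f(x)\|\ge M$, and let $y$ be the unit vector in the direction of $y_0-f(x)$. The move that Proposition \ref{chain} provides at $Ax$ is within $M\gamma$ of $Av$ for some $v\in V_0$ with $\|v\|\le MD$. Therefore
\[
\|f(x+v)-f(x)-\lambda y\|\le\frac\lambda2+\frac14\le\frac{3\lambda}4,
\]
and so $\|y_0-f(x+v)\|\le\|y_0-f(x)\|-1/4$. Using the segment $[x,x+v]$ as the path, we see that $f$ is $(V_0,4MD,R)$-steerable for $R=\max\{M,MD\Lip f\}$. By Proposition \ref{upgrade}, $Y$ is a uniform quotient of $X$.
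\end{proof}

Together with Proposition \ref{renorm}, this gives the converse of \cite[Theorem 4.3]{LR} for uniform quotients.

\begin{cor}\label{reflexive}
A separable reflexive Banach space satisfies exactly one of the following: it has an equivalent norm with property $(\beta)$, or it has every separable Banach space as a uniform quotient.
\end{cor}

For example, Tsirelson's space has Szlenk index greater than $\omega$. So it and its dual have $\ell_1$, $\ell_2$, $c_0$ and $C[0,1]$ as uniform quotients.

We also obtain a description of property $(\beta)$ in which no modulus or index appears.

\begin{cor}
A separable Banach space has an equivalent norm with property $(\beta)$ if and only if every Banach space that is a uniform quotient of it is reflexive.
\end{cor}

\begin{proof}
If $X$ has such a norm, then so do its uniform quotients by \cite{DKR}, and they are reflexive by Proposition \ref{renorm}. Conversely, if all uniform quotients of $X$ are reflexive, then $X$ is reflexive and $c_0$ is not one of them. Corollary \ref{reflexive} applies.
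\end{proof}

Lastly, the stability results of \cite{DKR,Z2} have a version without reflexivity.

\begin{cor}
Let $X$ and $Y$ be separable Banach spaces, with $Y$ a uniform or coarse quotient of $X$. If $\Sz(X)\le\omega$ and $\Sz(X^*)\le\omega$, then $\Sz(Y)\le\omega$ and $\Sz(Y^*)\le\omega$.
\end{cor}

\begin{proof}
Otherwise $T$ embeds into $Y$. The lifting in the proof of (iii)$\Rightarrow$(iv) uses nothing else about the target, so $T$ embeds into $X$. This contradicts Theorem \ref{converse}.
\end{proof}

\end{document}
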